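\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\codim}{codim}

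\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Crystalline periods]{Crystalline periods at points of large degree:\\
algebraic relations and unlikely intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that crystalline periods, at integral $p$-adic points of bounded ramification, satisfy the inequality of the Andr\'e--Grothendieck period conjecture once numbers of bounded degree over $\bQ_p$ are treated as constants. We deduce that, at such points, unlikely intersections in an arbitrary abelian scheme come from points of bounded degree.
\end{abstract}

\maketitle

\section{Introduction and main results}

Arithmetic differential equations \cite{char, pjets} were designed to carry over to $p$-adic fields the arguments by which differential algebra controls intersections over function fields. Over function fields the strongest such arguments are theorems of Ax--Schanuel type, which govern all algebraic relations among periods. This paper supplies an arithmetic counterpart, Theorem \ref{main}, and applies it to Pink's conjecture on unlikely intersections. We first fix some terminology.

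Let $p$ be an odd prime, $R=W(\ov{\mathbb F}_p)$ and $K=R[1/p]$. Let $\ov R$ be the valuation ring of an algebraic closure $\ov K$ of $K$. A $\ov K$-point $y$ of a $\bQ_p$-scheme has a {\it degree} $[\bQ_p(y):\bQ_p]\leq\infty$ and a {\it ramification} $e(y)=[K(y):K]$.

Let $X$ be a smooth quasi-projective $\bZ_p$-scheme. By a {\it geometric isocrystal} on $X$ we mean a vector bundle $E$ on $X_{\bQ_p}$ with a regular singular integrable connection $\nabla$, such that:

a) the restriction of $E$ to the generic fiber of the $p$-adic completion $\widehat X$ is given a structure of convergent $F$-isocrystal;

b) for every embedding $\bQ_p\subset\bC$ the local system of $E$ is an iterated extension of local systems underlying polarizable variations of $\bZ$-Hodge structure.

Examples are the de Rham cohomology of smooth projective families \cite{BO, Ogus}, the de Rham realizations of $1$-motives \cite{AB}, their Tate twists, and tensor constructions on these. For $x\in X(\ov R)$ with reduction $\ov x$ one has $E_x=E_{\ov x}\otimes_K\ov K$, where $E_{\ov x}$ is a $K$-vector space with a Frobenius. A {\it Tate point} is a pair $y=(x,v)$ with $v\in E_{\ov x}$ fixed by Frobenius. We view it as a point of the total space of $E$. The coordinates of $v$ in an algebraic basis of $E$ are the {\it periods} in our title.

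Fix a locally closed embedding of the total space of $E$ into a projective space. The {\it complexity} of an irreducible closed subvariety $Z\subset E_{\ov{\bQ}_p}$ is the maximum of its degree and of the degree over $\bQ_p$ of its field of definition. If $y=(x,v)$ is a smooth point of $Z$, we let $\fg_Z\subset\End(E_x)$ be the Lie algebra of the differential Galois group of the pull-back of $E$ to the smooth locus of $Z$. We let $\nabla v:T_yZ\to E_x$ be the covariant derivative of the tautological section.

\begin{theorem}
\label{main}
Let $E$ be a geometric isocrystal on $X$. For every $d$ there exists $N$ with the following property. Let $y=(x,v)$ be a Tate point with $e(x)\leq d$, lying on a subvariety $V$ of complexity at most $d$. Then $y$ is a smooth point of an irreducible closed subvariety $Z\subset V$ of complexity at most $N$ such that:

1) $\dim Z\geq \dim (\fg_Z\, v)$;

2) the image of $\nabla v:T_yZ\to E_x$ contains $[\fg_Z,\fg_Z]\,v$.
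\end{theorem}

Let now $A\to S$ be a projective abelian scheme. An irreducible subvariety $V$ of $A$ is {\it generating} if its geometric generic point lies in no proper algebraic subgroup of its fiber. A point of $V$ is {\it unlikely} if it lies in an algebraic subgroup of its fiber of codimension greater than $\dim V$. Pink's conjecture \cite[Conjecture 6.1]{Pink} predicts that the unlikely points of a generating $V$ are not Zariski dense.

\begin{corollary}
\label{local}
Assume $S$ is smooth and quasi-projective over $\bZ_p$ and $V\subset A_{\ov\bQ_p}$ is generating. For every $d$ there exist $N$ and a proper closed subset $V'\subset V$ with the following property. Let $P\in A(\ov R)$ be an unlikely point of $V\setminus V'$ with $e(P)\leq d$. Then the fiber through $P$ has a non-zero quotient which, together with the image of $P$, can be defined over an extension of $\bQ_p$ of degree at most $N$.
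\end{corollary}

For subgroup schemes one gets a statement over number fields. Let $L$ be a number field and $\fp$ a place of $L$ unramified over $p$. Let $S$ be smooth and quasi-projective over the local ring of $\fp$, with $S_L$ geometrically connected. Assume that all endomorphisms of the geometric generic fiber of $A$ are defined over $S$. Let $V\subset A_L$ be a geometrically irreducible subvariety dominating $S_L$. An irreducible closed $Y\subset V_{\ov L}$ is {\it atypical} if there is $f\in\End(A/S)$ with $Y\subset\ker f$ and $\codim_VY<\codim_A\ker f$.

\begin{corollary}
\label{global}
For every $d$ there exist $N$ and a proper closed subset $V'\subset V$ with the following property. If a point $P\in V(\ov L)\setminus V'$ is a maximal atypical subvariety, then at most $N$ of its conjugates over $L$ in $A(\ov{L_\fp})$ are integral and of ramification at most $d$. In particular, if such a $P$ is integral and unramified above $\fp$, then $[L(P):L]\leq N$.
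\end{corollary}

\begin{remark}
Assertion 1) has the shape of the generalized period conjecture \cite[\S 23.4]{motifs}: the transcendence degree of the parameters and the periods is at least the dimension of an orbit of a Galois group. The essential point is that $N$ is the same for all of the infinitely many residue discs. Here are three special cases.

1) For an ordinary Legendre curve $\mathcal E_\lambda$ over $R$, choose $v_0,v_1\in H^1_{dR}(\mathcal E_\lambda)$ with cup product $1$, such that Frobenius fixes $v_0$ and multiplies $v_1$ by $p$. Then $(\lambda,v_0,v_1)$ is a Tate point on a variety of dimension $4$, and its $SL_2$-orbit has dimension $3$. The curve has a lift of Frobenius exactly when $v_1$ is holomorphic. By \cite{BS} this is also exactly when its first $p$-jet space has non-constant functions. This single relation holds for $\lambda$ of arbitrarily large degree. By assertion 1), any system of relations defining a subvariety of codimension $2$ bounds the degree of $\lambda$.

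2) For $X=\mathbb G_m^n$ and the Kummer isocrystal, the points $(x,\log x)$ are Tate points. Assertion 1) becomes Schanuel's inequality modulo numbers of bounded degree.

3) For a smooth projective family, the class $v$ of an algebraic cycle on a fiber gives a Tate point of $\Fil^0E$, where $E=H^{2i}_{dR}(i)$. Here $\fg_Z$ is semisimple. Taking $V\subset\Fil^0E$, assertion 2) says that the image of the Kodaira--Spencer map $T_yZ\to E_x/\Fil^0$ contains $\fg_Zv$ modulo $\Fil^0$. So the conditions for $v$ to remain a Hodge class along $Z$ are independent to first order.
\end{remark}

\begin{remark}
The closest earlier results known to us are the following.

1) Over function fields the analogues of Theorem \ref{main} are due to Ax \cite{Ax} and, in general, to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} and Bakker and Tsimerman \cite{BT}.

2) Frobenius equations have been used to study particular relations, such as those defining torsion points and canonical lifts, by Buium \cite{pjets}, Hrushovski \cite{Hr}, Moonen \cite{Mo}, Scanlon \cite{Sc}, and Buium and Poonen \cite{BP}.

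3) For curves in a fixed abelian variety, Dogra and Pandit \cite{DP} used $p$-jets to bound the reductions and the degrees of unlikely points. Dogra and Saha \cite{DS} study unramified unlikely points on subvarieties of a fixed abelian variety, using $p$-jets and the theorem of Pink and R\"ossler \cite{PR}.

4) For a fixed abelian variety over $\ov\bQ$ the Zilber--Pink conjecture is proved in the preprint \cite{OAI}. In families, Gao and Habegger \cite{GH} treat torsion points. Barroero, Capuano, Ge and Tropeano \cite{BCGT} treat flat subgroup schemes when $V$ satisfies a non-degeneracy condition. Our corollaries need no such condition, and Corollary \ref{local} allows subgroups that do not extend over $S$. An announcement by Alp\"oge of the full Zilber--Pink conjecture, without a published proof, is reported in \cite{ZPs}. We do not use it.
\end{remark}

\begin{remark}
We do not prove Pink's conjecture. Nothing is asserted about points of bounded degree, for which one may take $Z=\{y\}$. Non-integral points and unbounded ramification are not treated, and $N$ is not effective.
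\end{remark}

\begin{remark}
The proof takes place in an ultrapower of $\ov K$ which carries both Frobenius and many true derivations. The construction of derivations compatible with analytic functions is modeled on \cite{Wi}. Steps 2 and 3 of the proof follow the method of \cite{Ax, BCFN}. The use of jets to linearize a difference equation is inspired by \cite{PZ}. Steps 4--6 play, for an arbitrary connection, the role that \cite{PR} plays for semi-abelian varieties.
\end{remark}

\section{Review of isocrystals and complements}

Extend the Frobenius of $K$ to an automorphism $\phi$ of $\ov K$. Let $E$ be a geometric isocrystal of rank $n$ on $X$. Let $U\subset X$ be an affine open set whose ring is generated by $T_1,\dots,T_m$. Let $U^1_d$ be the affinoid of pairs $(a,b)$ in the generic fiber of $\widehat U\times\widehat U$ with
$$|T_k(b)-T_k(a)^p|^d\leq |p|,\qquad k=1,\dots,m.$$
For $d=1$ this is the generic fiber of the first $p$-jet space $J^1(U)$. A point $x\in U(\ov R)$ is congruent to an $R$-point modulo a uniformizer of $K(x)$. Hence $(x,\phi x)\in U^1_d$ whenever $e(x)\leq d$.

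Choose a lift of Frobenius $\Phi$ on $\widehat U$. Parallel transport from $b$ to $\Phi(a)$, followed by the Frobenius structure, gives an isomorphism $\Psi(a,b):E_b\to E_a$. It is analytic on $U^1_d$, defined over $\bQ_p$, and horizontal in both variables. By the definition of the Frobenius of $E_{\ov x}$, a Tate point with $e(x)\leq d$ satisfies
\begin{equation}
\label{tate}
\Psi(x,\phi x)\,\phi(v)=v.
\end{equation}
This arithmetic differential equation of order one is all that we use about Tate points.

\begin{remark}
\label{facts}
We record the known results that will be needed.

1) In a rigid subanalytic family of subsets of the unit disc of $\bC_p$, the members that are finite have bounded cardinality. This follows from \cite[Theorem 1.6]{LR}. Also the number of isolated points in the fibers of a morphism of affinoids is bounded \cite{Li}.

2) Let $F\subset\cL$ be fields of characteristic zero with $F$ algebraically closed. If $\sum a_k\,du_k/u_k+df=0$ in $\Omega_{\cL/F}$, and the $a_k\in F$ are linearly independent over $\bQ$, then all $u_k$ lie in $F$; cf. \cite[Lemma 4]{Ax}.

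3) Let $\cD$ be a set of derivations of a field $\cK$ of characteristic zero, whose field $C$ of common constants is algebraically closed. Every linear system $\partial Y=-\omega(\partial)Y$, $\partial\in\cD$, has a Picard--Vessiot field $\cL=\cK(Y)$, with $Y\in GL_n(\cL)$ and with common constants $C$. It is unique up to isomorphism. The group $\Gal(\cL/\cK)$ of $\cK$-automorphisms commuting with $\cD$ has fixed field $\cK$. The derivations need not commute; cf. \cite{Ta}.

4) If a Lie subalgebra is Zariski dense in a connected complex linear algebraic group $G$, then it contains $[\Lie G,\Lie G]$ (Chevalley).

5) Consider a direct sum of pull-backs of $E$ to a smooth connected complex variety. Its monodromy is Zariski dense in its differential Galois group, because the singularities are regular. The identity component of this group has unipotent radical. Indeed it acts on the pure graded pieces through a semisimple group \cite[4.2.9]{De}.
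\end{remark}

Fix a non-principal ultrafilter on $\mathbb N$; ``almost all $i$'' refers to it. Let $\cK$ be the field of classes of sequences $(a_i)$ in $\ov K$ of bounded ramification. Let $\cO\subset\cK$ be the subring of classes of sequences in $\ov R$. Let $C\subset\cK$ be the subfield of classes of sequences of bounded degree. Both fields are algebraically closed and $\phi$ acts on both. Looking at minimal polynomials over $K$ one sees that
\begin{equation}
\label{periodic}
C=\{a\in\cK\ :\ \phi^ma=a\ \text{for some }m\geq1\}.
\end{equation}
The field $C$ has the cardinality of the continuum, so we may and do identify it with $\bC$.

Any $f\in\bQ_p\langle Z_1,\dots,Z_m\rangle$ defines, termwise, a map $\cO^m\to\cK$. Let $\cD$ be the set of derivations $\partial$ of $\cK$ which vanish on $C$ and satisfy
$$\partial f(z)=\sum_k\frac{\partial f}{\partial Z_k}(z)\,\partial z_k$$
for all such $m$ and $f$ and all $z\in\cO^m$. Since $\phi$ commutes with these maps, $\phi\cD\phi^{-1}=\cD$.

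\begin{lemma}
\label{constants}
The field of common constants of $\cD$ is $C$.
\end{lemma}

{\it Proof}.
Let $a$ be killed by $\cD$. Replacing $a$ by $1/a$ if necessary, we assume $a\in\cO$. By linear duality, $da\in\Omega_{\cK/\bQ_p}$ is a finite linear combination of forms $df(z)-\sum f_{Z_k}(z)dz_k$ and of forms $dc_l$ with $c_l\in C\cap\cO$. After scaling the $f$'s we may assume that their values lie in $\cO$. Let $z=(z_1,\dots,z_m)$ list $z_1=a$ and all the arguments and values that occur, and let $c=(c_1,\dots,c_s)$.

Let $\mathcal B$ be the image of the evaluation map $\bQ_p\langle Z,Z'\rangle\to\cK$ at $(z,c)$. It is an affinoid domain. The forms $df(z)-\sum f_{Z_k}(z)dz_k$ vanish in its module of continuous differentials. So in that module
\begin{equation}
\label{h}
h\,dZ_1\in\sum_l\mathcal B\,dZ'_l\qquad\text{for some }0\neq h\in\mathcal B.
\end{equation}
The kernel of the evaluation map is finitely generated. Hence, for almost all $i$, the $i$-th term of $(z,c)$ is a point of ${\rm Sp}\,\mathcal B$ at which $h\neq0$.

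For $t\in\bC_p^s$ let $\Xi_t$ be the set of values of $Z_1$ at the $\bC_p$-points of ${\rm Sp}\,\mathcal B$ with $Z'=t$ and $h\neq0$. By \eqref{h}, $Z_1$ is constant on each irreducible component of the fiber $Z'=t$ on which $h$ is not identically zero. So $\Xi_t$ is finite. By Remark \ref{facts}, 1), its cardinality is bounded independently of $t$. For algebraic $t$ it is stable under the absolute Galois group of $\bQ_p(t)$, so its elements have bounded degree over $\bQ_p(t)$. Taking for $t$ the terms of $c$ we get $a\in C$.
\qed

\bigskip

Let $y_i=(x_i,v_i)$ be Tate points with $e(x_i)\leq d$, and let $y=(x,v)\in E(\cK)$ be their class. Choose a basis of $E$ near the image of $x$ in $X_{\bQ_p}$. Then $v\in\cK^n$. The connection at $x$ is $d+\omega$ with $\omega\in\mathfrak{gl}_n\otimes\Omega_{\cK/C}$, and the connection at $\phi^jx$ is $d+\phi^j\omega$.

\begin{lemma}
\label{horizontal}
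There exists $\Psi\in GL_n(\cK)$ such that $\Psi\,\phi(v)=v$ and
$$\partial\Psi+\omega(\partial)\,\Psi=\Psi\,(\phi\omega)(\partial)\qquad\text{for all }\partial\in\cD.$$
\end{lemma}

{\it Proof}.
Almost all $x_i$ lie in $U(\ov R)$ for one affine open set $U$. Let $\Psi$ be the matrix of $\Psi(x,\phi x)$. The first equation is \eqref{tate}. An analytic function on $U^1_d$ is a restricted power series in the algebraic functions $T_k(a)$, $T_k(b)$ and $(T_k(b)-T_k(a)^p)^d/p$. So every $\partial\in\cD$ obeys the chain rule for its value at $(x,\phi x)$, and the same holds for quotients of such functions. The second equation therefore follows from the horizontality of $\Psi(a,b)$.
\qed

\section{Proof of Theorem \ref{main}}

The two assertions will be proved together.

\medskip

{\it Step 1}. Suppose the theorem fails for some $d$. Choose a counterexample $(y_i,V_i)$ for $N=i$, and let $y=(x,v)\in E(\cK)$ be the class of $(y_i)$. Let $Z$ be the locus of $y$ over $C$, that is, the smallest closed $C$-subvariety containing $y$. Its equations define, for almost all $i$, irreducible varieties $Z_i$ of dimension $\dim Z$ and of bounded complexity, with $y_i$ a smooth point of $Z_i$. The $V_i$ are cut out by equations of bounded degree over fields of bounded degree, so $Z_i\subset V_i$ for almost all $i$.

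The differential Galois group at the generic point of $Z$ is the stabilizer of a horizontal line in a tensor construction on $E$. This line gives a horizontal line on a neighborhood of $y_i$ in $Z_i$, which $\fg_{Z_i}$ must preserve. Hence if assertions 1) and 2) hold for $(Z,y)$, they hold for almost all $(Z_i,y_i)$, a contradiction.

It remains to prove 1) and 2) for $(Z,y)$. From now on $(y_i)$ may be any sequence of Tate points of bounded ramification.

\medskip

{\it Step 2}. By Lemma \ref{constants} and Remark \ref{facts}, 3), the system $\partial Y=-\omega(\partial)Y$ has a Picard--Vessiot field $\cL=\cK(Y)$. By Lemma \ref{horizontal} the systems attached to $\omega$ and $\phi\omega$ are equivalent. By uniqueness, $\phi$ extends to an automorphism of $\cL$ which normalizes $\cD$. Then $\Psi\,\phi(Y)=Yc$ for some $c\in GL_n(C)$. Put
$$w=Y^{-1}v\in\cL^n,\qquad \eta=Y^{-1}(dY+\omega Y)\in\mathfrak{gl}_n\otimes\Omega_{\cL/C}.$$
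We have $\phi w=c^{-1}w$. The elements of $\Gal(\cL/\cK)$ also act on $w$ through $GL_n(C)$. Moreover $d\eta=-\eta\wedge\eta$, and $\eta(\partial)=0$ for $\partial\in\cD$. The same two equations hold for every $\phi^j\eta$.

Let $W\subset\Omega_{\cL/C}$ be the $C$-span of the entries of all $\phi^j\eta$, $j\in\bZ$. It is stable under $\phi$. It is also stable under $\Gal(\cL/\cK)$, which multiplies each $\phi^jY$ on the right by constant matrices. We claim that
\begin{equation}
\label{indep}
W\otimes_C\cL\longrightarrow\Omega_{\cL/C}\quad\text{is injective.}
\end{equation}
Indeed, by Cartan's formula the Lie derivative along any $\partial\in\cD$ kills $W$. Take a shortest $\cL$-linear relation among $C$-independent elements of $W$, with one coefficient equal to $1$. Its Lie derivatives are shorter relations, so they are trivial. Thus all its coefficients lie in $C$, which is absurd.

\medskip

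{\it Step 3}. For a finite set $I\subset\bZ$ put $x_I=(\phi^jx)_{j\in I}$, and define $Y_I$ and $\eta_I$ in the same way. Let $W_I$ be the span of the entries of $\eta_I$. We write $0$ for $I=\{0\}$.

Let $\ell$ be a horizontal line, in a tensor construction on $\bigoplus_{j\in I}E_{\phi^jx}$ over $C(x_I)$, whose stabilizer is the differential Galois group. In the frame $Y_I$ the ratios of the coordinates of $\ell$ are killed by $\cD$. So $\ell=Y_I\ell'$ with $\ell'$ defined over $C$. Let $G_I$ be the identity component of the stabilizer of $\ell'$, with Lie algebra $\fg_I$. Since $\ell$ is horizontal, $\eta_I$ takes values in $\fg_I$. Note that
$$\fg_Z\otimes\cL=Y(\fg_0\otimes\cL)Y^{-1}.$$

By a {\it model} we mean a smooth connected complex variety $B$ whose function field is a subfield of $\cL$ over $C$, on which the finitely many objects under discussion are defined and regular. By Remark \ref{facts}, 5), the monodromy of $d+\eta_I$ on any model is Zariski dense in $G_I$, and $G_I$ has unipotent radical.

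Let $\fh\subset\fg_I$ be the smallest $C$-subspace in which $\eta_I$ takes its values. By \eqref{indep} these values fill $\fh\otimes\cL$. So the equation $d\eta_I=-\eta_I\wedge\eta_I$ shows that $\fh$ is a subalgebra. The monodromy lies in the corresponding connected Lie subgroup, so $\fh$ is Zariski dense in $G_I$. By Remark \ref{facts}, 4), it contains $[\fg_I,\fg_I]$. Since $G_I/[G_I,G_I]$ is a vector group, we get $\fh=\fg_I$. Thus $\lambda\mapsto\lambda(\eta_I)$ identifies the dual of $\fg_I$ with $W_I$.

\medskip

{\it Step 4}. Let $\cJ$ be the kernel of $W\otimes_C\cL\to\Omega_{\cL/C(w)}$. By \eqref{indep} it has dimension at most $n$. Let $J\subset W$ be the smallest $C$-subspace such that $\cJ\subset J\otimes\cL$ and $dJ\subset\bigwedge^2J$. In Steps 4--6 we prove that
\begin{equation}
\label{claim}
\cJ=J\otimes\cL\qquad\text{and}\qquad J\subset d\,C(w)+\sum_{k=1}^rC\,\frac{du_k}{u_k}
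\end{equation}
for some $u_1,\dots,u_r\in C(w)$ which are algebraically independent over $C$.

The space $J$ lies in some $W_I$, so it is dual to a quotient Lie algebra $\fq$ of $\fg_I$. Let $\theta\in\fq\otimes J$ be the image of $\eta_I$. Let $Q$ be the corresponding quotient of the simply connected cover of $G_I$. It is a simply connected algebraic group with unipotent radical. The monodromy of $\theta$ on any model is Zariski dense in $Q$. The group $\cA=\Aut(\fq)\times GL_n$ acts on $Q\times\mathbb A^n$. The minimality of $J$ has the following consequence:
\begin{equation}
\label{minimal}
\text{if $\fn\subset\fq$ is an ideal and the image of $(\theta,dw)$ contains $\fn\times0$, then $\fn=0$.}
\end{equation}
Indeed in that case $\cJ$ annihilates $\fn$, so $\cJ\subset\fn^\perp\otimes\cL$.

Fix a basis of $\fq$. By \eqref{periodic}, $\fq$ and $Q$ are defined over a finitely generated subfield $C_0\subset C$ which is fixed by some $\phi^m$. Let $\cG$ be the group generated by $\phi^m$ and $\Gal(\cL/\cK)$. Its fixed field in $\cL$ is contained in $C$. The group $\cG$ preserves $W$ and $C(w)$, hence also $\cJ$ and $J$. Therefore for each $\gamma\in\cG$ there is $\rho_\gamma\in\cA(C)$ with
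$$(\gamma\theta,\gamma w)=\rho_\gamma(\theta,w).$$
The first component of $\rho_\gamma$ respects brackets, because $\gamma\theta$ and $\theta$ satisfy the same Maurer--Cartan equation and $\theta$ is surjective.

Take a model $B$ on which $(\theta,dw)$ has constant rank. For $b\in B$ let $g_b$ be the germ of map to $Q$ with $g_b^{-1}dg_b=\theta$ and $g_b(b)=1$. Let $\cN_b\subset Q\times\bC^n$ be the image of the germ $(g_b,w)$. It is a germ of submanifold at $(1,w(b))$. Let $j_k(b)$ be its $k$-jet.

Then $j_k$ is a morphism from $B$ to the variety of $k$-jets of submanifolds at points of $\{1\}\times\mathbb A^n$. This variety and the action of $\cA$ on it are defined over $C_0$. View $j_k$ as an $\cL$-point. It is obtained by solving $g^{-1}dg=\theta$ in formal power series at the generic point of $B$, and it does not change when the function field of $B$ is enlarged. So its formation from $(\theta,w)$ commutes with $\cG$, and
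$$\gamma(j_k)=\rho_\gamma\, j_k\qquad\text{for }\gamma\in\cG.$$
It follows that $\cG$ preserves the orbit $\cA_\cL\cdot j_k$ and fixes its field of definition. So this orbit is defined over $C$. In other words $j_k$ maps a dense open subset of $B$ into a single $\cA$-orbit. Fix $b\in B(\bC)$ lying in these open subsets for all $k$, and put $\cN=\cN_b$ and $o=(1,w(b))$.

\medskip

{\it Step 5}. The Lie algebra $\fa=\fq\rtimes\Lie\cA$ acts on $Q\times\bC^n$ by vector fields, with $\fq$ acting by left translations. Let $\fs\subset\fa$ be the subalgebra of fields tangent to $\cN$. We show that $\fs$ is transitive on $\cN$.

Let $\fs_k\subset\fa$ consist of the fields whose normal component along $\cN$ has vanishing $k$-jet at $o$. The $\fs_k$ decrease, so $\fs_k=\fs$ for large $k$. Let $\tau\in T_bB$. By Step 4, $dj_k(\tau)=\xi\cdot j_k(b)$ for some $\xi\in\Lie\cA$. For $b'$ near $b$, the $k$-jet of $\cN$ at $(g_b(b'),w(b'))$ is $g_b(b')\cdot j_k(b')$. Its derivative in the direction $\tau$ is $a\cdot j_k(b)$, where $a=\theta(\tau)+\xi$. Thus, to first order, the flow of $a$ carries the $k$-jet of $\cN$ at $o$ to the $k$-jet of $\cN$ at a nearby point. This says that $a\in\fs_k$ and that the value of $a$ at $o$ is the image of $\tau$. Hence $\fs$ spans $T_o\cN$.

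Continue $(g_b,w)$ analytically to the universal cover of $B$. An element of $\fa$ lies in $\fs$ exactly when it is everywhere tangent to this map. Deck transformations change the map by left translations, which form a Zariski dense subgroup of $Q$. Therefore $Q$ normalizes $\fs$, and left translations preserve the Zariski closure of $\cN$.

In particular $\fs\cap\fq$ is an ideal of $\fq$, and it contains $[\fq,\fs]$. Since it is an ideal, its vector fields span $(\fs\cap\fq)\times0$ in the left invariant frame of $Q$ at every point. By \eqref{minimal} it is zero. So $\fs$ commutes with left translations. Hence $\fs$ lies in the Lie algebra of $Q\times GL_n$, where $Q$ now acts by right translations.

\medskip

{\it Step 6}. Let $\Sigma\subset Q\times GL_n$ be the smallest algebraic subgroup whose Lie algebra contains $\fs$. By Step 5 the germ $\cN$ is a local orbit of $\fs$. So it lies in $\Sigma o$ and is Zariski dense there. Left translations commute with $\Sigma$ and preserve the closure of $\Sigma o$, so they preserve $\Sigma o$ itself. Thus $\Sigma o=Q\times O$, where $O\subset\mathbb A^n$ is a variety with generic point $w$.

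Let $\Sigma_o$ be the stabilizer of $o$. Consider the commutative linear algebraic group $\Lambda=\Sigma/\Sigma_o[\Sigma,\Sigma]$ and the natural surjection $\pi:Q\times O\to\Lambda$. For $q\in Q$ the function $\pi(qg,w)\,\pi(g,w)^{-1}$ on $Q\times O$ is $\Sigma$-invariant, hence equal to a constant $\chi(q)$. So
$$\pi(g,w)=\chi(g)\,h(w),\qquad\text{where }h(w)=\pi(1,w).$$
Here $\chi:Q\to\Lambda$ is a homomorphism. Its image is unipotent because the radical of $Q$ is unipotent. Hence $h$ maps $O$ onto the maximal torus quotient of $\Lambda$. Evaluating a basis of the characters of $\Lambda$ at $h(w)$, we get algebraically independent elements $u_1,\dots,u_r\in C(w)$.

Let $\ov\fs\subset\Lie\Lambda$ be the image of $\fs$. By Remark \ref{facts}, 4), $\fs$ contains $[\Lie\Sigma,\Lie\Sigma]$. So the tangent spaces to $\cN$ are the preimages of $\ov\fs$ under $\pi^{-1}d\pi$. That is, they are defined in $Q\times O$ by
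\begin{equation}
\label{leaf}
d\chi(\theta)+h^{-1}dh\in\ov\fs.
\end{equation}
The vectors of the form $(q,0)$ in the image of $(\theta,dw)$ are therefore exactly those with $d\chi(q)\in\ov\fs$. These $q$ form an ideal of $\fq$, which is zero by \eqref{minimal}.

Two things follow. First, $\theta$ vanishes on every derivation that kills $C(w)$, so $\cJ=J\otimes\cL$. Second, $d\chi$ embeds $\fq$ into $\Lie\Lambda/\ov\fs$. By \eqref{leaf}, every element of $J$ is then the pull-back by $h$ of an invariant form on $\Lambda$. Such a pull-back lies in $d\,C(w)+\sum C\,du_k/u_k$. This proves \eqref{claim}.

\medskip

{\it Step 7}. Let $J_0=J\cap W_0$ and let $\fk\subset\fg_0$ be its annihilator. The forms in $J_0$ are closed, so $\fk\supset[\fg_0,\fg_0]$. Let $D$ range over the derivations of $\cL$ over $C(w)$. By \eqref{claim} the values $\eta(D)$ fill $\fk\otimes\cL$. Since $v=Yw$ we have $\nabla_Dv=Y\eta(D)w$. Hence
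\begin{equation}
\label{image}
\{\nabla_Dv\}=Y(\fk\otimes\cL)Y^{-1}v.
\end{equation}
This proves assertion 2).

For assertion 1), let $F\subset\cK$ be the algebraic closure of $C(x)$. Let $\ell$ and $\ell'$ be as in Step 3, for $I=\{0\}$. The frames that send $\ell'$ to $\ell$ form a variety over $F$. Choose an $F$-point $Y'$ in its component through $Y$. Then $Y=Y'g$ with $g\in G_0(\cL)$, and
$$\eta=g^{-1}\eta'g+g^{-1}dg\qquad\text{with }\eta'\in\fg_0\otimes\Omega_{F/C}.$$
An element $\alpha\in J_0$ has the form $\lambda(\eta)$, where $\lambda$ kills commutators. So $\lambda$ is the differential of an additive character of $G_0$. It follows that $\alpha$ is exact in $\Omega_{\cL/F}$.

Let $\mathcal U$ be the group generated by $u_1,\dots,u_r$. By \eqref{claim} we can write $\alpha=df+\sum a_k\,du'_k/u'_k$, with $u'_k\in\mathcal U$ and with the $a_k\in C$ linearly independent over $\bQ$. By Remark \ref{facts}, 2), the $u'_k$ lie in $F$. On the other hand $J_0$ contains no non-zero exact form of $\Omega_{\cL/C}$: if $df\in W$ then $\cD$ kills $f$, so $f\in C$. Therefore $\mathcal U\cap F$ has rank at least $\dim J_0$. So $F\cap C(w)$ has transcendence degree at least $\dim J_0$ over $C$.

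The derivations $D$ in \eqref{image} kill $F\cap C(w)$. Hence their restrictions to $F(v)$ span a space of dimension at most $\dim Z-\dim J_0$. The vector $\nabla_Dv$ depends only on this restriction. We conclude that
$$\dim Z\geq\dim J_0+\dim(\fk\, w)\geq\dim(\fg_0\,w)=\dim(\fg_Z\,v).$$
This is assertion 1).
\qed

\section{Proof of Corollaries \ref{local} and \ref{global}}

Take $X=A$. Let $\cH$ be the pull-back to $X$ of the first de Rham homology of $A/S$. Let $M$ be the de Rham realization of the $1$-motive $[\bZ\to A\times_SX]$ given by the tautological section. We have an exact sequence of geometric isocrystals \cite{AB}
$$0\to\cH\to M\to\cO_X\to0.$$
Here $\Fil^0M$ surjects onto $\cO_X$, and $\cH/\Fil^0\cH=\Lie A$. Put $E=\Hom(M,\cH)$.

Let $P_i\in A(\ov R)$ be points of bounded ramification, and let $H_i$ be an algebraic subgroup of the fiber through $P_i$ which contains $P_i$. Let $P\in A(\cK)$ be the class of $(P_i)$ and $Z_P$ its locus over $C$. Let $A_P$ be the fiber through $P$, viewed over the algebraic closure $F$ of $C(P)$. Let $A''\subset A_P$ be the smallest abelian subvariety such that a non-zero multiple of the image of $P$ in $A_P/A''$ comes from a $C$-point of the $F/C$-trace. For almost all $i$ it gives an abelian subvariety $A''_i$ of the fiber through $P_i$.

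\begin{lemma}
\label{typical}
For almost all $i$ we have $\dim Z_P\geq\dim A''_i-\dim(A''_i\cap H_i)$.
\end{lemma}

{\it Proof}.
Choose an endomorphism $\epsilon_i$ of the fiber such that $\epsilon_iP_i=0$ and $(\ker\epsilon_i)^0=H_i^0$. It defines a morphism from the $1$-motive of $P_i$ to the fiber. Its realization is a Tate point $(P_i,v_i)$ of $\Fil^0E$, and $v_i$ restricts to $\epsilon_i$ on $\cH$. We apply Section 3 to this sequence.

We first show that $J_0=0$. Suppose $0\neq\alpha\in J_0$. By Step 7, $\alpha$ is not exact. So by \eqref{claim} it has a non-zero residue along some boundary divisor of a smooth compactification of a model $B$. After a finite cover we may assume that the monodromy group $G$ of $M$ on $B$ is connected. The periods of $\alpha$ are the values on the monodromy of an additive character of $G$.

Now $G$ is an extension of a semisimple group by a submodule of the fiber of $\cH$. So an additive character of $G$ is determined by an invariant linear form on this submodule, and such a form extends to an invariant form on the fiber of $\cH$. By the theorem of the fixed part \cite{De} it comes from a constant quotient $A_0$ of the abelian scheme over $B$. Hence the periods of $\alpha$ factor through the map on $H_1$ induced by the morphism $B\to A_0$ given by $P$. That morphism extends to the smooth compactification. So all residues of $\alpha$ vanish, a contradiction.

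Thus $\fk=\fg_0$, and by \eqref{image} the vectors $\nabla_Dv$ fill $\fg_Zv$. Since $v\in\Fil^0E$, the class of $\nabla_Dv$ modulo $\Fil^0E$ depends only on the restriction of $D$ to $C(P)$. So the image of $\fg_Zv$ in $E/\Fil^0E$ has dimension at most $\dim Z_P$.

By Andr\'e's theorem on the monodromy of $1$-motives \cite[Theorem 3]{An}, the monodromy algebra of $M$ on $Z_P$ contains $\fu=\Hom(M/\cH,\cH(A''))$. Writing $\epsilon$ for the class of $(\epsilon_i)$ acting on $\cH$, we have $\fu\, v=\Hom(M/\cH,\epsilon\cH(A''))$. An element of this space lies in $\Fil^0E$ exactly when its image lies in $\Fil^0\cH$. So the image of $\fu\,v$ in $E/\Fil^0E$ is isomorphic to $\epsilon(\Lie A'')$, and the lemma follows.
\qed

\bigskip

{\it Proof of Corollary \ref{local}}.
Let $k_0\subset\ov\bQ_p$ be a countable algebraically closed field over which $A_{\ov\bQ_p}\to S_{\ov\bQ_p}$ and $V$ are defined. Enumerate the proper closed $k_0$-subvarieties of $V$. If the corollary fails, choose a counterexample $P_i$ for $N=i$ outside the first $i$ of them. Let $H_i\ni P_i$ be a subgroup of codimension greater than $\dim V$.

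Then $P$ is a generic point of $V$ over $k_0$, so it lies in no proper algebraic subgroup of $A_P$. Since $\dim Z_P\leq\dim V$, Lemma \ref{typical} shows that $A'=A_P/A''$ is not zero. A multiple of the image $P'$ of $P$ comes from the trace of $A'$. As $P'$ lies in no proper subgroup, the trace maps onto $A'$. Hence the pair $(A',P')$ is defined over $C$. So almost all $P_i$ satisfy the conclusion with one fixed $N$, a contradiction.
\qed

\bigskip

{\it Proof of Corollary \ref{global}}.

\medskip

{\it Step 1}. Extend scalars to the ring of integers of $L_\fp$, which is \'etale over $\bZ_p$. We show that, outside a proper closed subset of $V$, the maximal atypical points which are integral and of ramification at most $d$ have bounded degree over $\bQ_p$.

Otherwise choose such points $P_i$ with degrees tending to infinity and with $P$ generic in $V$ over $\ov L$. Then $\dim Z_P>0$. Let $f_i$ be endomorphisms with $f_iP_i=0$ and $\codim\ker f_i>\dim V$. Let $Z_i\subset V$ be the varieties defined by $Z_P$ as in Step 1 of Section 3. Since $P$ is generic, $A''$ is the fiber of an abelian subscheme of $A$, which we also denote by $A''$. Choose $f_i'\in\End(A/S)$ with $f_i'P_i=0$ and $(\ker f'_i)^0=(\ker f_i)^0+A''$. By Lemma \ref{typical},
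$$\codim\ker f'_i\geq\codim\ker f_i-\dim Z_P>\dim V-\dim Z_i.$$

Over a connected \'etale cover of a dense open subset of $Z_P$, a multiple of the tautological section of $A/A''$ is the image of a constant point under a homomorphism from a constant abelian scheme. For almost all $i$ the same holds over a neighborhood of $P_i$ in $Z_i$. Compose this homomorphism with the map induced by $f_i'$. The kernel of the composite is constant. So the resulting section, which vanishes at $P_i$, vanishes identically. Thus $Z_i$ lies in the kernel of a non-zero multiple of $f'_i$, and the component containing $Z_i$ of the intersection of $V$ with this kernel is atypical. This contradicts the maximality of $P_i$.

\medskip

{\it Step 2}. We may take the closed subset $V'$ of Step 1 to be defined over $L$. There are only finitely many extensions of $\bQ_p$ of bounded degree. So there is a finite extension of $L_\fp$, with ring of integers $\cO'$, such that all the points considered in Step 1 outside $V'$ lie in $A(\cO')$. Cover the compact set $A(\cO')$ by finitely many closed polydiscs on which the fiberwise logarithm $A\to\Lie(A/S)$ is analytic.

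Let $P\notin V'$ be a maximal atypical point, and choose $f$ with $fP=0$ and $\codim\ker f>\dim V$. Its conjugates over $L$ are maximal atypical points, hence isolated points of $V\cap\ker f$. The logarithm is injective near the zero section. So the conjugates that lie in $A(\cO')$ are isolated solutions $P'\in V$ of the equation $f(\log P')=0$. On each polydisc this equation is analytic in $(P',f)$, where $f$ ranges over $\End(A/S)\otimes\bZ_p$. By Remark \ref{facts}, 1), the number of its isolated solutions is bounded independently of $f$.
\qed

\end{document}
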